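# The Tits–Weiss conjecture over local-global rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that every norm similarity of an Albert algebra over a local-global ring, for instance over any semilocal ring, is a scalar multiple of a product of $U$-operators. For fields this is due to Thakur and to Alsaody, Chernousov and Pianzola. Our proof does not use the field case, and assumes nothing about characteristic, regularity or residue fields. We deduce the $R$-triviality of the structure group scheme, and the Kneser–Tits conjecture over these rings for the indices $E_{7,1}^{78}$ and $E_{8,2}^{78}$. The number of $U$-operators needed is bounded by an absolute constant, which is at least five. The theorem can fail over a Dedekind domain.*

## 1. Introduction

The aim of this paper is to extend the Tits–Weiss conjecture, and with it the $R$-triviality of the structure group, from fields to rings. Tits and Weiss [TW] conjectured that the group $\mathrm{Str}(A)$ of norm similarities of an Albert algebra $A$ over a field is generated by scalars and $U$-operators. Thakur [Th1] and, independently, Alsaody, Chernousov and Pianzola [ACP] proved that $\mathbf{Str}(A)$ is $R$-trivial. Through Gille's theorem [G, Thm. 7.2], this gives the Kneser–Tits conjecture for the indices $E_{7,1}^{78}$ and $E_{8,2}^{78}$, and then the Tits–Weiss conjecture.

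Less is known over rings. Gille and Stavrova [GS] extended $R$-equivalence to group schemes. In isotropic rank at least $2$, they compared the Whitehead group over a regular semilocal domain *containing a field* with the one over its fraction field. Over such domains this gives the Kneser–Tits conjecture for $E_{8,2}^{78}$. See also [GS2] for discrete valuation rings containing a field, and [V] for solvability results over semilocal rings.

We prove the Tits–Weiss conjecture over every local-global (LG) ring. This class contains all semilocal rings, all zero-dimensional rings and the ring of all algebraic integers. In particular, mixed characteristic, nilpotents and the residue field $\mathbb F_2$ are allowed.

The proofs over fields use the list of subalgebras of a division algebra, which has no analogue over a ring. We instead construct the factorization by successive choices of vectors subject to open conditions. Such choices can be made over an LG ring once they can be made over finite and algebraically closed fields, where we give explicit solutions. A short identity, (3.2) below, replaces the norm principle used in [ACP].

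**Remark.** Several ideas come from the field case. The plan of finding a cyclic cubic subalgebra in an isotope, and of using its Galois automorphism to produce an invariant subalgebra of rank $9$, is Thakur's [Th1, Th2]. Over fields, Lemma 3.1 is due to Wang and Yanchevskii. Lemma 3.2 is Merkurjev's formula for norms of unitary elements, and we adapt a known linear-algebra proof of it (cf. [KMRT, Ch. III, Exercise 12]). Lemma 3.5 adapts Haile's proof of Wedderburn's theorem [KMRT, §19].

## 2. Preliminaries

**(a) LG rings and towers.** A commutative ring $k$ is *LG* if every polynomial over $k$ whose values generate the unit ideal takes a unit value. Finite algebras over LG rings are LG, and finitely generated projective modules of constant rank over an LG ring are free [EG, GN]. In §§2–4, $k$ is an LG ring.

Residue fields are taken at maximal ideals. A *test field* is a finite residue field of $k$, or the algebraic closure of an infinite one.

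A *tower over* a scheme $X$ is a morphism $Y\to X$ that is a finite composite of quasi-compact open immersions and projections of vector bundles. If no base is named, it is $\operatorname{Spec}k$. We describe a tower by listing the successive choices and the open conditions on them.

**Lemma 2.1.** *Let $Y$ be a tower with a point over every test field. Then $Y(k)\ne\emptyset$, and $Y(k)\to Y(\kappa)$ is onto for each residue field $\kappa$.*

*Proof.* There is a principal open set $D(f)\subset\mathbb A^n_k$ with a morphism $D(f)\to Y$ that is onto on points over every field. This follows by induction on the length of the tower: a vector bundle on $D(f)$ is a quotient of a trivial bundle, and an open set $\bigcup D(f_i)$ is covered in this way by $D(\sum t_if_i)$.

By hypothesis $f$ takes a nonzero value on each residue field, so it takes a unit value on $k$. If $f(x)$ is a unit modulo an ideal $I$, choose $\varepsilon\in I$ with $\varepsilon k+f(x)k=k$. The LG property applied to $f(x+\varepsilon t)$ gives a point of $D(f)(k)$ congruent to $x$ modulo $I$. ∎

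A *family* in a $k$-group scheme $H$ is a morphism from a tower to $H$ taking the value $1$ at some $k$-point. Given a set of families, let $\Gamma(S)\subset H(S)$ be the subgroup generated by their values on $S$-points. The set is *generating* if $\Gamma(F)=H(F)$ for all test fields $F$.

**Lemma 2.2.** *Fix a generating set of families in $H$, and a tower $Y\to H$ with a point over every test field. Then every coset $\Gamma(k)h$ in $H(k)$ meets the image of $Y(k)$.*

*Proof.* A word $\omega$ in the families and their inverses gives a morphism $x\mapsto\omega(x)h$ from a product of towers to $H$. Pulling back $Y$ gives a tower $Y_\omega$. Let $f_\omega$ be a polynomial for $Y_\omega$ as in the last proof. Over each test field some $Y_\omega$ has a point, so the values of all the $f_\omega$ generate the unit ideal. Finitely many words suffice for this. Since each family takes the value $1$, their concatenation $\omega$ gives a tower $Y_\omega$ with a point over every test field. Apply Lemma 2.1. ∎

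**(b) Albert algebras, isotopes, $U$-operators.** Our reference for (b)–(d) is [GPR, Chs. VI, VII, IX]. An Albert algebra $A$ is a faithfully flat form of the split one. It has norm $N$, adjoint $\#$ with polarization $\times$, a regular trace form $T$, and operators
$$U_xy=T(x,y)x-x^\#\times y.$$
The group $\mathrm{Str}(A)$ consists of the linear bijections $g$ with $N\circ g=\nu(g)N$ for some $\nu(g)\in k^\times$. Let $\mathcal I=\mathcal I(A)$ be the subgroup generated by $k^\times$ and the $U_a$ with $a$ invertible. It is normal, since $gU_ag^{-1}=U_{ga}U_{g1}^{-1}$.

For invertible $x$, let $A_x$ be the isotope with identity $x$. It has the same groups $\mathrm{Str}$ and $\mathcal I$ as $A$. A norm similarity $g:A\to A'$ is an isomorphism $A_x\to A'_{gx}$.

**(c) Tits process, subalgebras of rank 9.** Let $K$ be a quadratic étale $k$-algebra. Let $B$ be an Azumaya $K$-algebra of degree $3$ with a unitary involution $\sigma$, and let $B_+$ be its set of symmetric elements. We write $N,T,\#$ also for the reduced norm, trace and adjoint of $B$.

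Write $K=k[\theta]$, so that $d=\theta-\bar\theta$ is a unit and $B=B_+\oplus\theta B_+$. Put $\operatorname{Im}(a+\theta b)=b$ for $a,b\in B_+$.

For a unit $u\in B_+$ with $N(u)=\mu\bar\mu$, the Albert algebra $J(B,\sigma,u,\mu)=B_+\oplus B$ has
$$N(b,x)=N(b)+T_K(\mu N(x))-T(bxu\sigma(x)),$$
$$(b,x)^\#=(b^\#-xu\sigma(x),\ \bar\mu\,\sigma(x)^\#u^{-1}-bx).$$
For $B=D\times D^{\rm op}$ and $u=1$, this is the first construction $J(D,\mu)=D^3$, with
$$(x_0,x_1,x_2)^\#=(x_0^\#-x_1x_2,\ \mu^{-1}x_2^\#-x_0x_1,\ \mu x_1^\#-x_2x_0).$$

A *subalgebra of rank $9$* will mean a subalgebra $J\subset A$ that is a form of $M_3(k)^+$. We use the following standard facts.

- $J=B_+$ for some $(B,\sigma)$, and each automorphism of $J$ extends uniquely to a $k$-automorphism of $(B,\sigma)$.
- The inclusion of $J$ extends to an isomorphism $J(B,\sigma,u,\mu)\cong A$. This uses the LG property, which makes the rank one $B$-module $J^\perp$ free.

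Put $\sigma'=\operatorname{Int}(u)\circ\sigma$. Substitution in the norm formula shows that
$$J(B,\sigma,u,\mu)\to J(B,\sigma',1,\mu^2\bar\mu^{-2}),\qquad (b,x)\mapsto(bu^{-1},\mu^{-1}ux)\tag{2.1}$$
is a norm similarity.

Call $x\in B$ *regular* if $1,x,x^2$ are independent over every residue field of $K$. If $x,x'$ are regular with the same characteristic polynomial, then
$$\{y\in B: xy=yx'\}\text{ is a free rank one }K[x]\text{-module, and its generators are units.}\tag{2.2}$$
Indeed, after a faithfully flat base change, $x$ and $x'$ are conjugate to the same companion matrix. So the module is invertible, hence free.

**(d) Cubic étale subalgebras.** Let $E\subset A$ be a cubic étale subalgebra. For $w\in E^\perp$, let $-Q(w)$ be the $E$-component of $w^\#$. For $y\in A$ with component $w$ in $E^\perp$, put
$$\delta_E(y)=N(w)^2-4N(Q(w)).$$
If $\delta_E(y)$ is a unit, then $E$ and $y$ generate a subalgebra of rank $9$ (see also [PT]). The group $\mathbf{Aut}(A/E)$ of automorphisms fixing $E$ pointwise is simply connected of type $D_4$. We call $E$ *cyclic* if it is Galois with group $\mathbb Z/3$. Split algebras are allowed.

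**(e) Models over test fields.** Let $F$ be a test field. The groups of $F$-points of the simply connected simple groups occurring below are perfect and simple modulo their centres, except for $SU_3(\mathbb F_2)$.

The algebra $A_F$ is split. Any two embeddings of a cubic étale algebra in $A_F$ are conjugate under $\mathrm{Aut}(A_F)$; for finite $F$ this follows from Lang's theorem. So if $L\subset A_F$ is cyclic, with generating automorphism $\rho$, we may assume
$$A_F=J(D,1),\qquad D=\operatorname{End}_F(L)=L\oplus Lj\oplus Lj^2,\qquad j=\rho,$$
with $L$ in the first summand. Here $j^3=1$ and $N(\lambda+\alpha j^{\pm1})=N(\lambda)+N(\alpha)$ for $\lambda,\alpha\in L$. For $w\in L^\perp$, the element $Q(w)$ is the $L$-component of $w_1w_2-w_0^\#$. In particular $\delta_L(j)=1$.

The element $w=(0,1,\lambda+\alpha j)$ has $Q(w)=\lambda$ and $N(w)=1+N(\lambda)+N(\alpha)$. Hence
$$w\mapsto(Q(w),N(w))\ \text{ maps }L^\perp\text{ onto }L\times F.\tag{2.3}$$

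Similarly we may take $B_F=M_3(K_F)$, with $\sigma$ equal to conjugation followed by reflection in the antidiagonal. The matrices
$$n=E_{12}+E_{23},\qquad w_0=dE_{21}-dE_{32}+E_{13}$$
are symmetric and regular. The matrix $w_0$ is invertible and orthogonal to $F[n]$, and
$$T\big(w_0^{-1}(m_0+m_1n+m_2n^2)\big)=m_2.\tag{2.4}$$
If $F$ is finite, $(B_F)_+$ contains a cubic field extension of $F$.

**(f) $R$-triviality.** Following [GS], two $k$-points of a group scheme are *directly $R$-equivalent* if they are the values at $0$ and $1$ of a point over $k[t][1/P]$, for some $P$ with $P(0),P(1)\in k^\times$. This generates $R$-equivalence.

We can now state the Main theorem.

**Theorem** (see Theorem 3.8, Corollary 3.9). *Let $A$ be an Albert algebra over an LG ring $k$. Then every element of $\mathrm{Str}(A)$ is a scalar multiple of a product of $U$-operators, and $\mathbf{Str}(A)(k')/R=\{1\}$ for every LG $k$-algebra $k'$.*

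## 3. Generation results

**Algebras of degree 3.** Fix $(B,\sigma)$ as in §2(c).

**Lemma 3.1.** *Every $p\in B^\times$ with $N(p)\in k^\times$ is a product of symmetric units.*

*Proof.* Let $\Sigma$ be the group generated by the symmetric units. It is normal in $B^\times$, because $pap^{-1}=(pa\sigma(p))(p\sigma(p))^{-1}$. It does not change if $\sigma$ is replaced by $\operatorname{Int}(a^{-1})\circ\sigma$ for a symmetric unit $a$, since the new symmetric elements form $a^{-1}B_+$.

First let $x$ be a regular unit with characteristic polynomial in $k[t]$. Apply (2.2) to $x$ and $\sigma(x)$. The involution $\sigma$ acts semilinearly on the resulting module over $K\otimes k[x]$. By descent the module has a symmetric generator $y$. Then $xy$ is symmetric too, so $x\in\Sigma$.

Let $H$ be the group scheme of units whose norm lies in $\mathbb G_m$. The symmetric units form a generating family in $H$. Indeed, over a test field $F$ they have all norms in $F^\times$, and they generate a normal subgroup containing $1+n$, hence containing $SL_3(K_F)$.

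Define a tower over $H$ as follows.

1. Write $p=a+\theta b$. Require $a$ to be invertible and $c=a^{-1}b$ to be regular. Then $c$ is symmetric for $\sigma'=\operatorname{Int}(a^{-1})\circ\sigma$. Put $p'=a^{-1}p=1+\theta c$.
2. Choose a $\sigma'$-symmetric unit $w$ orthogonal to $k[c]$, such that the linear form $m\mapsto\operatorname{Im}T(w^{-1}mp'^{-1})$ maps $k[c]$ onto $k$.
3. Choose a unit $m$ in the kernel of this form such that $x=p'm^{-1}w$ is regular.

At a $k$-point of the tower, $T(x)=0$, and $T(x^{-1})$ and $N(x)$ lie in $k$. So $x\in\Sigma$, and therefore $p\in\Sigma$.

Over a test field take $p=1+\theta n$ and $w=w_0$. By (2.4), the linear form is $T_K(\theta)m_0-m_1$. Take $m=1+T_K(\theta)n$. Then $x$ is an upper unitriangular matrix times $w_0$, so the first basis vector is cyclic for $x$, and $x$ is regular. Lemma 2.2 completes the proof. ∎

Let $U(B,\sigma)$ be the unitary group.

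**Lemma 3.2.** *For every $p\in B^\times$ there is $r\in U(B,\sigma)$ with $N(r)=N(p)/\overline{N(p)}$.*

*Proof.* The elements $p$ with this property form a group. It contains every unit $\lambda=\lambda_0+\lambda_1s+\lambda_2s^2$ with $s\in B_+$ and $\lambda_i\in K$, since we can take $r=\lambda\sigma(\lambda)^{-1}$. These units form a generating family in $B^\times$: over a test field they include the symmetric units and have all possible norms.

Consider the open set of $p$ for which $a\mapsto\operatorname{Im}(pa)$ is a bijection of $B_+$ and the solution of $\operatorname{Im}(pa)=1$ is a unit. For such $p$ we have $pa=\theta+s$ with $s\in B_+$, so $p$ has the required property.

By Lemma 2.2, it remains to find a point of this open set over each test field $F$. For $p=\theta+s$, the map is $a\mapsto a+d^{-1}(sa-as)$, and the solution is $a=1$. So we need $\theta+s$ invertible and no difference of eigenvalues of $s$ equal to $\pm d$ (in either component, if $K_F$ is split).

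For algebraically closed $F$, a general $s$ will do. For $F=\mathbb F_q$, take $s$ in a cubic field extension of $F$ with $s^q-s\notin\{0,\pm d\}$. This excludes at most $3q<q^3$ elements. ∎

**Lemma 3.3.** *The elements $\lambda\sigma(\lambda)^{-1}$, with $s\in B_+$ of separable characteristic polynomial and $\lambda\in K[s]^\times$, form a generating family in the unitary group. Moreover, $U(B,\sigma)$ is generated by the elements $\lambda\sigma(\lambda)^{-1}$ with $\lambda\in(EK)^\times$ and $E\subset B_+$ cubic étale.*

*Proof.* A suitable $s$ exists over $k$ by Lemma 2.1, so this is a family. Over a test field $F$ its values generate a normal subgroup. This subgroup contains the $F$-points of a maximal torus, which is of order $q^3\pm1$ for a suitable $s$ if $F=\mathbb F_q$. That torus contains the centre, contains elements with separable characteristic polynomial, and maps onto the group of determinants.

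So the normal subgroup is everything. This also holds in the exceptional case $U_3(\mathbb F_2)$, since every proper normal subgroup of $PGU_3(\mathbb F_2)=3^2{:}SL_2(\mathbb F_3)$ lies in $PSU_3(\mathbb F_2)$.

By Lemma 2.2, it now suffices to treat $r\in U(B,\sigma)$ with separable characteristic polynomial. Then $K[r]=EK$, where $E=K[r]\cap B_+$ is cubic étale. Hilbert's Theorem 90 for $EK/E$ gives $r=\lambda\sigma(\lambda)^{-1}$. ∎

**Proposition 3.4.** *Let $J=B_+\subset A$ be a subalgebra of rank $9$.*

1. *For each $p\in B^\times$, some element of $\mathcal I$ restricts on $J$ to $b\mapsto pb\sigma(p)$.*
2. *Every element of $\mathrm{Str}(A)$ that fixes $J$ pointwise lies in $\mathcal I$.*

*Proof.* Both statements are preserved by (2.1), so let $A=J(B,\sigma,1,\mu)$. Call $(p,r)\in B^\times\times U(B,\sigma)$ *admissible* if $N(r)=N(p)/\overline{N(p)}$. For such a pair,
$$\psi(p,r)(b,x)=(pb\sigma(p),\ \sigma(p)^\#xr)$$
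is a norm similarity. We have $\psi(p,r)\psi(p',r')=\psi(pp',r'r)$, and $\psi(a,1)=U_a$ for units $a\in J$. By Lemma 3.1, $\psi(p,1)\in\mathcal I$ whenever $(p,1)$ is admissible.

**Claim 1.** *If $g\in\mathrm{Str}(A)$ becomes, after a faithfully flat base change, a product of scalars and of operators $U_a$ with $a$ in $J$, then $g\in\mathcal I$.*

With $H$ as in Lemma 3.1, consider the homomorphism $\mathbb G_m\times H\to\mathbf{Str}(A)$ given by $(t,p)\mapsto t\psi(p,1)$. Its kernel is $\{(t^{-2},t)\}\cong\mathbb G_m$. The fibre over $g$ is thus a $\mathbb G_m$-torsor, and it is trivial because $\operatorname{Pic}k=0$. This proves the claim. By (2.1), it holds for every subalgebra of rank $9$.

**Claim 2.** *$\psi(p,r)\in\mathcal I$ for every admissible pair.*

For given $r$, the statement does not depend on $p$. By Lemma 3.3, we may therefore assume $(p,r)=(\lambda,\lambda\sigma(\lambda)^{-1})$ with $\lambda\in(EK)^\times$. We apply Claim 1 to the subalgebra $E\oplus EK\subset A$. This has rank $9$, as it is a form of $J(k^3,1)\cong M_3(k)^+$.

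After base change to $K$, we have $A=J(D,\mu)$, and the subalgebra is $E^3$. Up to a factor $U_a$ with $a\in E$, we may assume $\lambda=(e,1)$ with $e\in E^\times$. Then $\psi(p,r)$ is
$$(x_0,x_1,x_2)\mapsto(ex_0,\ x_1e,\ e^{-1}x_2e^\#).$$
On the other hand,
$$U_{(0,0,a)}(x_0,x_1,x_2)=(\mu^{-1}a^\#x_2,\ \mu^{-1}x_0a^\#,\ ax_1a).$$
Hence $\psi(p,r)=N(e)\,U_{(0,0,e^{-1})}U_{(0,0,1)}^{-1}$, which proves the claim.

Statement 1 now follows from Lemma 3.2. For statement 2, note that $g$ is an automorphism, so it preserves $J^\perp=B$. Since $(b,0)\times(0,x)=(0,-bx)$, it commutes with left multiplication by $B_+$. The set $B_+$ generates $B$ as a $k$-algebra, as one checks on geometric fibres. Thus $g(0,x)=(0,xr)$ for some $r\in B^\times$. Compatibility with $\#$ gives $r\sigma(r)=1$ and $N(r)=1$. So $g=\psi(1,r)\in\mathcal I$. ∎

The last argument works over any $k$-algebra. It identifies $\mathbf{Aut}(A/J)$ with the special unitary group of $(B,\sigma')$, in the notation of (2.1).

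**Cyclic Albert algebras.** We next find a cyclic subalgebra in an isotope.

**Lemma 3.5.** *The algebra $B$ contains a cyclic cubic étale $K$-subalgebra $C$, with generating automorphism $\rho$, which has an automorphism $\iota$ of order $2$ extending the conjugation of $K$ and satisfying $\iota\rho\iota=\rho^{-1}$. If $K=k\times k$, we can take $C$ to be generated by one element.*

*Proof.* We define a tower.

1. Choose a regular $s\in B_+$.
2. Choose a unit $w\in B_+$ orthogonal to $k[s]$, such that $m\mapsto T(w^{-1}m)$ maps $k[s]$ onto $k$.
3. Choose a unit $m$ in the kernel of this form such that $h=m^{-1}w$ is regular.

Then $T(h)=T(h^{-1})=0$, so $h^3\in k^\times$ and $h^\#=h^2$. Also $h$ is symmetric for $\sigma_1=\operatorname{Int}(m^{-1})\circ\sigma$.

4. Choose a $\sigma_1$-symmetric $v$ orthogonal to $k[h]$, such that the bilinear form $T(v^\#xy)$ on $k[h]$ is regular. There is then a unique $m'\in k[h]$ with $T(v^\#m')=1$ and $T(v^\#m'h)=T(v^\#m'h^2)=0$. Require $m'$ to be a unit.

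Put $\xi=m'^{-1}v$ and $\xi_i=h^i\xi h^{-i}$ for $i\in\mathbb Z/3$. Since $\xi^\#=N(m')^{-1}v^\#m'$, both elements $x=\xi h^{\pm1}$ satisfy $T(x)=T(x^\#)=0$. Hence $x^\#=x^2$. These two equations read
$$\xi^\#=\xi_1\xi_2,\qquad \xi^\#=\xi_2\xi_1.$$
So the $\xi_i$ commute with one another.

5. Choose $\eta\in K$ such that $\zeta=\xi_0+\eta\xi_1$ has separable characteristic polynomial. If $K=k\times k$, require $\eta=0$.

At a $k$-point of the tower, $C=K[\zeta]$ is cubic étale and is its own centralizer. It therefore contains the $\xi_i$ and is generated by them, so it is stable under $\rho=\operatorname{Int}(h)$.

If $\rho$ were trivial on a geometric fibre, we would have $C=K[h]$ there. Then $\xi\in C\cap C^\perp=0$, which is absurd. Thus $C/K$ is cyclic. The involution $\operatorname{Int}(m'^{-1})\circ\sigma_1$ fixes $h$ and $\xi$, so it restricts to the required $\iota$.

It remains to find points over a test field $F$. Take $s=n$, $w=w_0$ and $m=1$, so that $h=w_0$. In both cases below, $v$ lies in a cyclic algebra on which $h$ acts as a generator, and $T(v)=0\ne T(v^\#)$. Then condition 4 holds, and $m'$ is a scalar.

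If $K_F$ is a field, take $v=\operatorname{diag}(d,0,-d)$. Each coincidence between two diagonal entries of $\zeta$ excludes at most one $\eta$, and $|K_F|\ge4$.

If $K_F$ is split, identify $(B_F)_+$ with $M_3(F)^+$. Let $L$ be a cyclic cubic algebra over $F$, a field if $F$ is finite. As $h$ is regular with characteristic polynomial $t^3-N(h)$, it is conjugate to $\alpha j\in\operatorname{End}_F(L)$, where $N(\alpha)=N(h)$. The quadratic form $T(v^\#)$ is nonzero on the trace zero plane of $L$, and it vanishes on the scalars in that plane. So we can choose a generator $v$ of $L$ with $T(v)=0\ne T(v^\#)$, and take $\eta=0$. Lemma 2.1 now applies. ∎

Let $\mathcal U\subset A\times A$ be the open set of pairs $(a,y)$ such that $a$ has separable characteristic polynomial and $\delta_{k[a]}(y)$ is a unit. By §2(e), it has points over all test fields.

**Proposition 3.6.** *Some isotope of $A$ contains a cyclic cubic étale subalgebra $L=k[l]$.*

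*Proof.* A $k$-point of $\mathcal U$ gives a subalgebra of rank $9$. By (2.1), we may assume $A=J(B,\sigma,1,\mu)$, with $\mu\bar\mu=1$.

Take $C,\rho,\iota$ from Lemma 3.5. Form the cyclic algebra $\Delta=C\oplus C\tau\oplus C\tau^2$, with $\tau^3=\mu$ and $\tau c=\rho(c)\tau$. The rule $\tau\mapsto\tau^{-1}$ extends $\iota$ to a semilinear automorphism of $\Delta$ of order $2$. Hence $\Delta=D\otimes K$ for an Azumaya $k$-algebra $D$ of degree $3$. Lemma 3.5, applied to $D\times D^{\rm op}$, gives a cyclic cubic étale subalgebra $L=k[l]\subset D$. From now on $\rho$ denotes a generator of its Galois group.

The algebra $L$ splits $D$, so $\Delta\otimes L=\operatorname{End}_{K\otimes L}(P)$ for some module $P$. This module is invertible over $C\otimes L$, hence free. The action of $\tau$ on it shows that $\mu$ is a norm from $C\otimes L$. So there is a unit $x\in B\otimes L$ with $N(x)=\mu^{-1}$. The element
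$$z=\big((x\sigma(x))^{-1},\,x\big)\in A\otimes L$$
is unimodular, and satisfies $z^\#=0$ and $N(z)=0$.

For $a,b\in A\otimes L$, put $z'=U_aU_bz$. Again $z'^\#=0$ and $N(z')=0$. Define
$$\epsilon:L\to A,\qquad\epsilon(\lambda)=\sum_{i=0}^2(1\otimes\rho^i)(\lambda z').$$

We can choose $a,b$ so that $\epsilon(1)$ is invertible. By Lemma 2.1, it is enough to do so over a test field $F$. Embed $L_F$ in $A_F$, and let $e\in L_F\otimes L_F\subset A_F\otimes L_F$ be the separability idempotent.

Over each field factor of $L_F$, the quadratic form $b\mapsto T(e,U_bz)$ is nonzero. Indeed, on the irreducible cone $b^\#=0$, which spans the algebra, it equals $T(b,e)T(b,z)$. Choose $b$ so that $\beta=T(e,U_bz)$ is a unit of $L_F$, and take $a=e$. Then $z'=\beta e$, and $\epsilon(1)=\beta$ is invertible.

Now pass to the isotope with identity $\epsilon(1)$. The conjugates $z_1,z_2,z_3$ of $z'$ satisfy
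$$z_i^\#=0,\qquad\textstyle\sum z_i=1,\qquad N(\sum t_iz_i)=t_1t_2t_3.$$
Thus $T(z_i)=1$. The identities $1\times z_i=1-z_i$ then give $z_2\times z_3=z_1$, and similarly for the other indices. So the $z_i$ span a split cubic étale subalgebra, and $\epsilon$ is an embedding of algebras. ∎

**Lemma 3.7.** *Let $L=k[l]\subset A$ be cyclic. Each of the groups $H=\mathbf{Aut}(A)$ and $H=\mathbf{Aut}(A/L)$ has a generating set of families with $\Gamma(k)\subset\mathcal I$.*

*Proof.* Consider the subalgebras $J$ generated by $k$-points $(a,y)$ of $\mathcal U$, with $a=l$ in the second case. For each $J$, take the commutators of two values of the family in Lemma 3.3, viewed in the special unitary group $\mathbf{Aut}(A/J)\subset H$. Their $k$-values lie in $\mathcal I$ by Proposition 3.4. Over a test field $F$ they generate the derived group of the unitary group, which is $\mathbf{Aut}(A/J)(F)$.

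Let $\kappa$ be the residue field underlying $F$. By Lemma 2.1, every pair over $\kappa$ of the kind considered lifts to $k$. So $\Gamma(F)$ is normalized by $H(\kappa)$, and it is not abelian.

If $\kappa$ is finite, this gives $\Gamma(F)=H(F)$. If $\kappa$ is infinite, $\Gamma(F)$ is closed, being generated by closed connected subgroups, and $H(\kappa)$ is Zariski dense. So $\Gamma(F)$ is normal, and again equals $H(F)$. ∎

**Main theorem.**

**Theorem 3.8.** *For every Albert algebra $A$ over an LG ring, $\mathrm{Str}(A)=\mathcal I(A)$.*

*Proof.* By Proposition 3.6, we may assume that $A$ contains a cyclic subalgebra $L=k[l]$, with generating automorphism $\rho$. Put $W=L^\perp$. For $x\in L^\times$, the map $\lambda\mapsto\lambda x$ embeds $L$ in $A_x$, so we may pass to such isotopes.

Let $g\in\mathrm{Str}(A)$. Since $\mathcal I$ is normal, we may multiply $g$ on either side by elements of $\mathcal I$.

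**Step 1.** *We may assume $gx'=x$ for some $x,x'\in L^\times$.*

Suppose that $x\in L$ and $w\in W$ are invertible and
$$T(x,w^\#)=0.\tag{3.1}$$
We also have $T(x^\#,w)=0$. So $U_wx^\#$ and $U_xw^\#$ both equal $-x^\#\times w^\#$. As $x^\#=N(x)U_x^{-1}x$, this says
$$N(x)\,U_wU_x^{-1}x=N(w)\,U_xU_w^{-1}w.\tag{3.2}$$
In particular $w\in\mathcal Ix$.

Define a tower over $\mathbf{Str}(A)$.

1. Require that $w\mapsto gw$ map $W$ onto $A/W$.
2. Choose an invertible $w$ in the kernel of this map, such that the linear forms $T(\,\cdot\,,w^\#)$ and $T(\,\cdot\,,(gw)^\#)$ each map $L$ onto $k$.
3. Choose units $x'$ and $x$ of $L$ in their respective kernels.

At a $k$-point, (3.2) gives $w\in\mathcal Ix'$ and $gw\in\mathcal Ix$, which is what we need.

Over a test field, use the model of §2(e). Take $g(x_0,x_1,x_2)=(x_1,x_2,x_0)$, which satisfies condition 1. Take
$$w=(j,\ j,\ \lambda j^{-1}+\alpha),\qquad 0\ne\lambda\in L,\quad T(\lambda)=0,\quad\alpha\in\{0,1\}.$$
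Then $w,gw\in W$, with $Q(w)=\rho(\lambda)$ and $Q(gw)=\lambda$. Also $N(w)=2+N(\lambda)+\alpha$, which is nonzero for a suitable $\alpha$. We can take $x=x'=1$.

Finally, the family $(t,a)\mapsto tU_a$ is generating. Over a test field it generates a normal subgroup containing a noncentral isometry, hence all isometries. Its multipliers include all squares and all cubes. So Lemma 2.2 completes Step 1.

**Step 2.** *We may assume $g(\lambda)=e\rho(\lambda)$ for all $\lambda\in L$, with $e\in L^\times$.*

Pass to $A_x$. Step 1 then gives an embedding of algebras $\varphi:L\to A$ and a unit $x_1\in L$ with $g(\lambda x_1)=\varphi(\lambda)$.

Consider the open set of $\gamma\in\mathbf{Aut}(A)$ for which $\delta_L(\gamma\varphi(l))$ is a unit. By conjugacy of embeddings, it has a point over a test field $F$ provided some $y\in A_F$ has the same characteristic polynomial as $l$ and has $\delta_L(y)\ne0$.

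To find $y$, choose $\lambda\in L_F$ with $T(\lambda)=0$ and $T(l\lambda)=\pm1$. Replacing $\lambda$ by $-\lambda$ if necessary, we have $1-4N(\lambda)\ne0$. By (2.3), there is $w\in W_F$ with $Q(w)=\lambda$ and $N(w)=T(l\lambda)$. For $y=l+w$,
$$N(t-y)=N(t-l)-T((t-l)\lambda)-N(w)=N(t-l),$$
and $\delta_L(y)=1-4N(\lambda)\ne0$.

By Lemmas 2.2 and 3.7, we may therefore assume that $L$ and $\varphi(L)$ lie in a subalgebra $B_+$ of rank $9$. By (2.2), there is $p\in B^\times$ with $p\varphi(\lambda)p^{-1}=\rho(\lambda)$ for all $\lambda\in L$. Applying $\sigma$ shows that $p\sigma(p)$ centralizes $L$, so it lies in $L^\times$. Thus
$$p\varphi(\lambda)\sigma(p)=p\sigma(p)\,\rho(\lambda).$$
Proposition 3.4(1) completes Step 2.

**Step 3.** *We may assume that $g$ is an automorphism inducing $\rho$ on $L$.*

Put $x=\rho(e)$. Then $N(e)^{-1}U_xg$ sends $\lambda x$ to $\rho(\lambda)x$. Pass to $A_x$.

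**Step 4.** *Such an automorphism lies in $\mathcal I$.*

For $c\in\mathbf{Aut}(A)$, all minors of size $25$ of $c-1$ vanish. It suffices to check this for the split group, which is smooth over $\mathbb Z$. There it holds because semisimple elements are dense and the zero weight space has dimension $3$. So the kernel of $c-1$ is a vector bundle of rank $3$ on the open set where $c-1$ has rank $24$.

Define a tower over $\mathbf{Aut}(A/L)$ by requiring that $\gamma g-1$ have rank $24$, and then choosing $y$ in its kernel with $\delta_L(y)$ a unit.

Over a test field $F$, choose $r\in SL_3(F)$ with $r^3-1$ invertible. For $F=\mathbb F_q$, an element of order $q^2+q+1$ in a cubic field extension will do. The automorphism
$$c(x_0,x_1,x_2)=(jx_0j^{-1},\ jx_1r^{-1},\ rx_2j^{-1})$$
induces $\rho$ on $L$, and its fixed space is $F[j]\oplus0\oplus0$. So $\gamma=cg^{-1}$ and $y=j$ give a point of the tower.

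By Lemmas 2.2 and 3.7, we may assume that $g$ fixes an element $y$ with $\delta_L(y)$ a unit. Then $g$ stabilizes the rank $9$ subalgebra $J=B_+$ generated by $L$ and $y$, and $g^3$ is the identity on $J$.

The corresponding automorphism of $(B,\sigma)$ has order dividing $3$, so it is trivial on $K$. Since $\operatorname{Pic}K=0$, it is $\operatorname{Int}(p)$ for some $p\in B^\times$. Compatibility with $\sigma$ gives $p\sigma(p)\in k^\times$. Hence $g$ acts on $J$ as a scalar multiple of $b\mapsto pb\sigma(p)$. The two parts of Proposition 3.4 now give $g\in\mathcal I$. ∎

**Corollary 3.9.** *Let $A$ be an Albert algebra over an LG ring $k$.*

1. *$\mathbf{Str}(A)(k')/R=\{1\}$ for every LG $k$-algebra $k'$.*
2. *$\mathrm{Str}(A)\to\mathrm{Str}(A/IA)$ is onto for every ideal $I$ of $k$.*
3. *There is an integer $n_0$, independent of $k$ and $A$, such that every element of $\mathrm{Str}(A)$ has the form $tU_{a_1}\cdots U_{a_{n_0}}$.*

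*Proof.* For 1, the paths $1+t(s-1)$ and $U_{1+t(a-1)}$ join $1$ to the scalar $s$ and to $U_a$.

For 2, apply the theorem over $k/I$. Invertible elements of $k/I$ and of $A/IA$ lift to invertible elements, by the proof of Lemma 2.1.

For 3, suppose that $(k_i,A_i,g_i)$ requires more than $i$ factors, for each $i$. The ring $\prod k_i$ is LG. Albert algebra structures on a free module of rank $27$ are the points of the affine scheme $GL_{27}/F_4$ over $\mathbb Z$. So $\prod A_i$ is an Albert algebra over $\prod k_i$, and $(g_i)$ contradicts the theorem. ∎

## 4. The Kneser–Tits conjecture for $E_{7,1}^{78}$ and $E_{8,2}^{78}$

**Theorem 4.1.** *Let $\mathbf G$ be a simply connected simple group scheme of type $E_7$ or $E_8$ over an LG ring $k$. Let $P^\pm$ be opposite parabolic subgroups whose common Levi subgroup $M$ has derived group of type $E_6$. Then $\mathbf G(k)$ is generated by the $k$-points of the unipotent radicals $U^\pm$.*

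*Proof.* Let $\mathbf G(k)^\dagger$ be the subgroup they generate. As a scheme, $U^+$ is a vector bundle. For $g\in\mathbf G(k)$, the open set of $u\in U^+$ with $ug\in U^-MU^+$ has points over all residue fields [SGA3, XXVI.5.2]. By Lemma 2.1, it suffices to prove $M(k)\subset\mathbf G(k)^\dagger$.

Suppose the type is $E_7$. We recall the description of the split group in terms of the split Albert algebra $A$ (see [L]). There are isomorphisms $x_\pm:A\to U^\pm$, and
$$M=\{(g,t)\in\mathbf{Str}(A)\times\mathbb G_m:\nu(g)=t^2\}.$$
With a suitable sign in $x_-$, the elements $w(a)=x_+(a)x_-(a^{-1})x_+(a)$ satisfy
$$w(a)w(1)^{-1}=(U_a,N(a)).$$
All of this is equivariant under $\mathbf{Aut}(A)$.

The triple $(\mathbf G,P^+,P^-)$ is a twist of the split one by a torsor under the Levi subgroup of the adjoint group, which is $\mathbf{Str}(A)$. The quotient $\mathbf{Str}(A)/\mathbf{Aut}(A)$ is the open set of invertible elements of $A$. Its twist is a tower with points over all test fields, so it has a $k$-point. Hence the torsor reduces to $\mathbf{Aut}(A)$, and the description above holds for $\mathbf G$ with some Albert $k$-algebra $A$.

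The map $(g,t)\mapsto t^{-1}g$ is an isomorphism $M\to\mathbf{Str}(A)$. It sends $w(a)w(1)^{-1}$ to $N(a)^{-1}U_a$, which is the scalar $a^{-1}$ when $a\in k^\times$. Theorem 3.8 shows that these elements generate $M(k)$.

Suppose the type is $E_8$, and use Bourbaki's numbering. Let $\mathbf G'$ be the derived group of the Levi subgroup of type $E_7$ containing $M$. It is simply connected, so $(M\cap\mathbf G')(k)\subset\mathbf G(k)^\dagger$ by the first case.

The root $\alpha_8$ is orthogonal to the roots of $M$. So the root groups of $\pm\alpha_8$ are defined over $k$, and since $\operatorname{Pic}k=0$ they generate a copy of $SL_2$. Therefore $\alpha_8^\vee(k^\times)\subset\mathbf G(k)^\dagger$. Finally, $M=(M\cap\mathbf G')\rtimes\alpha_8^\vee(\mathbb G_m)$. ∎

## 5. Limits of the Main theorem

Some hypothesis on the ring is necessary.

**Proposition 5.1.** *Theorem 3.8 fails for the split Albert algebra over the Dedekind domain $k=\mathbb R[X,Y]/(X^2+Y^2-1)$.*

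*Proof.* Let $A_0=J(M_3(\mathbb R),1)$. An element of $\mathrm{Str}(A_0\otimes k)$ is a loop in $\mathrm{Str}(A_0)=\mathbb R^\times\times E_6(\mathbb R)$. Let $r\in SL_2(k)\subset SL_3(k)$ be the rotation matrix with entries $X,\pm Y$, and put
$$g(x_0,x_1,x_2)=(x_0,\ x_1r^{-1},\ rx_2).$$
This is the standard circle in a root subgroup $SL_2$. It therefore generates $\pi_1(E_6(\mathbb R))=\mathbb Z/2$.

The loop $g$ lies in the connected group $F_4(\mathbb R)$. Hence the components of $A_0^\times=\mathrm{Str}(A_0)/F_4(\mathbb R)$ are simply connected. So every loop $U_a$ is null-homotopic, as is every scalar loop, and $g\notin\mathcal I$. ∎

We do not determine the least possible $n_0$ in Corollary 3.9. The next result shows that it is at least $5$.

**Proposition 5.2.** *Some Albert division algebra over a field has a norm similarity that is not a scalar multiple of a product of four $U$-operators.*

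*Proof.* Let $V$ be the split Albert algebra over a field $k_0$ of characteristic $0$, and let $G$ be its group of norm isometries. Choose $k_0$ and a maximal torus $S\subset G$ so that the Galois group acts on characters through the whole Weyl group. The generic torus has this property.

By [LMMR], the essential $3$-dimension of $S$ is $m-6$. Here $m$ is the least rank of a permutation module for a Sylow $3$-subgroup of the Weyl group that maps to the character lattice with finite cokernel of order prime to $3$. The image of such a module contains the image of a basis vector outside the root lattice.

A standard parabolic subgroup of the Weyl group whose order is divisible by $9$ contains $W(A_2\times A_2)$. It therefore fixes only weights in $\mathbb Z\omega_2+\mathbb Z\omega_4$, which lies in the root lattice. Since the Sylow subgroup has order $81$, we get $m\ge27$. Thus $\operatorname{ed}(S)\ge21$.

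Every nonzero $S$-equivariant rational map $V\dashrightarrow V$ is consequently dominant. Indeed, the Galois group permutes the $27$ weights transitively, so all weight coordinates of the map are nonzero. Then $S$ acts generically freely on the image, whose dimension must be at least $21+6$.

Twist $V$ by the generic $S$-torsor over $k_0(V)^S$, and choose an invertible element as identity. This gives an Albert algebra $A$ with $S(k_0)\subset\mathrm{Str}(A)$. The elements of $A$ are the equivariant rational maps just considered. So no nonzero element of $A$ lies in the twist of a proper closed $S$-stable subset of $V$. Taking the subset $N=0$ shows that $A$ is a division algebra.

For $g\in G$ and invertible $v\in V$, put
$$z(g,v)=gU_vU_{gv}^{-1}g\in G.$$
This expression is $G$-equivariant and unchanged by isotopy. For $g\in F_4$ we have $z(g,1)=g^2$, so $z(g,v)$ is regular in $G$ for general $(g,v)$. We can therefore fix $g\in S(k_0)$ such that the $v$ with $z(g,v)$ not regular lie in a proper closed $S$-stable subset. Hence $z(g,v)$ is regular for every invertible $v\in A$.

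Suppose that $g=tU_aU_b^{-1}U_cU_v^{-1}$ in $\mathrm{Str}(A)$. Using $U_{gv}=gU_vg^*$, where $*$ is the adjoint for $T$, we find
$$z(g,v)=(U_aU_b^{-1})(U_cU_a^{-1})(U_bU_c^{-1}).$$
This commutes with every isometry fixing $a$, $b$ and $c$. For a general triple these isometries include a group $\mathbf{Aut}(A_a/J)$ with $J$ of rank $9$, which has dimension $8$. By semicontinuity, the stabilizer of any triple has dimension at least $8>6$. So $z(g,v)$ is not regular, a contradiction. ∎
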